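\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\db}{\bar\partial}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fact}[1]{\smallskip\noindent{\bf Fact #1}.}
\newcommand{\step}[1]{\smallskip\noindent{\sl #1}.}

\begin{document}

\title[A Miyaoka-Yau inequality for CR $3$-manifolds]{A Miyaoka-Yau inequality\\
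for CR $3$-manifolds without Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\chi(M)-3\tau(M)+\nu(J)\geq0$ for every Stein filling $M$ of a contact
$3$-manifold and every compatible CR structure $J$, embeddable or not; here $\nu$ is the
Biquard-Herzlich invariant. In particular, the round structure is the unique absolute
minimum of the Burns-Epstein invariant on the standard contact $3$-sphere.
\end{abstract}
\maketitle

\section{Introduction.}

Complete Einstein metrics with a symmetric model at infinity express invariants of
their boundary as curvature integrals, and inequalities follow whenever the integrand
has a sign. The basic example is the asymptotically {\sl real} hyperbolic case in
dimension $4$, where M.~T.~Anderson \cite{An} bounded the renormalized volume of
C.~R.~Graham \cite{Gra} from above by a multiple of the Euler characteristic.

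For an asymptotically {\sl complex} hyperbolic Einstein ({\sc ache}) $4$-manifold $(M,g)$,
the boundary at infinity is a contact $3$-manifold $(X,H)$ with a strictly pseudoconvex CR
structure $J$. M.~Herzlich \cite{He} defined an invariant renormalized volume
$\mathcal V$ of $g$, and O.~Biquard and M.~Herzlich \cite{BH} defined an invariant
$\nu(J)$ of arbitrary closed CR $3$-manifolds. They satisfy
\begin{align}
\chi(M)-\frac{\mathcal V}{4\pi^2}
 &=\frac1{8\pi^2}\int_M\Big(|W|^2-\frac{\Scal^2}{24}\Big),\label{gb}\\
\chi(M)-3\tau(M)+\nu(J)
 &=\frac1{8\pi^2}\int_M\Big(3|W^-|^2-|W^+|^2+\frac{\Scal^2}{24}\Big),\label{bh}
\end{align}
where $\tau$ is the signature. Up to a factor $3$ and an additive constant, $\nu$ is the
invariant $\mu$ of Burns and Epstein \cite{BE1} whenever the latter is defined. If $g$ is
K\"ahler, then $|W^+|^2=\Scal^2/24$. Hence $\mathcal V=\frac{4\pi^2}3(2\chi+3\tau-\nu)$,
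and the analogue $\mathcal V\leq4\pi^2\chi$ of Anderson's bound becomes the Miyaoka-Yau
inequality
\begin{equation}\label{my}
\chi(M)-3\tau(M)+\nu(J)\ \geq\ 0 ,
\end{equation}
which goes back to \cite{BE2}. Y.~Rollin \cite{Ro} extended \eqref{my} to {\sc ache}
manifolds with a non-zero Kronheimer-Mrowka invariant.

No metric appears in \eqref{my}, yet these proofs require an Einstein metric on $M$ that
induces the given $J$. A CR $3$-manifold is in general not embeddable, so that it has no
K\"ahler filling, and Einstein fillings on a prescribed manifold are available only for
special structures and their small deformations \cite{Bi}. Even on the standard contact
sphere, what is known for general $J$ is local: J.-H.~Cheng and J.~M.~Lee \cite{CL2} showed
that the round structure is a strict local minimum of $\mu$. That it is the absolute
minimum would follow from the convergence of the gradient flow of $\mu$, a problem raised
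in \cite{Ch}.

\medskip

The purpose of this paper is to remove the Einstein metric from the hypotheses. Contact
structures are cooriented, and $J$ is {\sl compatible} with $H$ if $d\eta(\cdot,J\cdot)$ is
positive definite on $H$ for a positive contact form $\eta$. The results are the following.

\begin{theo}\label{theo1}
Let $M$ be a Stein filling of a closed contact $3$-manifold $(X,H)$. Then every CR
structure $J$ compatible with $H$ satisfies
\[ \chi(M)-3\tau(M)+\nu(J)\ \geq\ 0 . \]
If equality holds, then $J$ is spherical.
\end{theo}

\begin{theo}\label{theo2}
Every CR structure $J$ compatible with the standard contact structure of $S^3$ satisfies
$\mu(J)\geq-1$, with equality if and only if it is equivalent to the round one.
\end{theo}

The structure $J$ in Theorem \ref{theo1} is unrelated to the complex structure of $M$.
One may therefore fix $M$ and vary $J$, or do the opposite.

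\begin{cor}\label{cor1}
Theorem \ref{theo1} holds for any compact complex surface $M$ with strictly pseudoconvex
boundary. In particular, the CR structure at infinity of a non-compact convex cocompact
complex hyperbolic surface is an absolute minimum of $\nu$ among all CR structures with
the same contact structure.
\end{cor}

\begin{cor}\label{cor2}
For each closed contact $3$-manifold, $3\tau-\chi$ is bounded above on the set of its Stein
fillings. For the Boothby-Wang structure on the circle bundle of degree $-n<0$ over a
surface of genus $q$, every Stein filling satisfies
\[ 3\tau-\chi\ \leq\ n+\frac{(q-1)^2}{n}-3 , \]
and this is sharp when $n=q-1$.
\end{cor}

Corollary \ref{cor2} should be compared with the lower bound for $2\chi+3\tau$ due to
A.~Stipsicz \cite{St}. The Euler characteristic of the Stein fillings of a given contact
manifold can be unbounded \cite{BV}.

\medskip

The proof replaces Einstein's equation by a gauge-theoretic one. The left-hand side of
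\eqref{my} is a Chern-Weil integral for a $PU(2,1)$-connection on $M$. It is non-negative
if the connection solves a version of the Kapustin-Witten equations \cite{KW} for this
real group, and we solve these, up to an arbitrarily small error, by a degree argument
starting from the Cheng-Yau metric. Such equations usually lack compactness because the
Higgs field can blow up \cite{Tau}. The main point is an a priori estimate that excludes
this. It applies because the CR structure can be changed very slowly along the end of
$M$, so that the background metric stays uniformly close to being K\"ahler-Einstein.

Several ingredients are borrowed. In the K\"ahler case, the connection is the one used by
C.~Simpson \cite{Si} to prove the Miyaoka-Yau inequality; see \cite{Tan} for its relation
to the Kapustin-Witten equations. The estimate combines E.~Witten's integration by parts for
monopoles on K\"ahler surfaces \cite{Wi} with M.~Gromov's use of a bounded primitive of the
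K\"ahler form \cite{Gro}. Prescribing a monopole at infinity by means of a contact structure
follows \cite{KM,Ro}. Note also that P.~Feehan and T.~Leness \cite{FL} have proposed a
different approach, through non-abelian monopoles, to the Miyaoka-Yau inequality for
closed $4$-manifolds; we prove nothing about the closed case.

\section{Definitions and notations.}

From now on $M$ denotes the interior of the filling, $\eta$ is a fixed contact form, and
the end of $M$ is identified with $]r_0,+\infty[\times X$. To a compatible $J$ we associate
$\gamma=d\eta(\cdot,J\cdot)$ and the model metric
\[ g_\infty=\tfrac14\big(dr^2+e^{2r}\eta^2+e^r\gamma\big), \]
normalized so that its holomorphic sectional curvature tends to $-4$. A tensor is in
$C^\infty_a$ if it is $O(e^{-ar})$ together with all its covariant derivatives. The volume
grows like $e^{2r}$, so $C^\infty_a$ is contained in all the Sobolev spaces $W^{j,2}$ when
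$a>1$. The Levi-Civita connection is denoted by $D$. We shall use the following results;
see also \cite[section 2 and Fact 4]{He} and \cite[section 2]{BHR}.

\begin{theo}[\cite{BH}]\label{formal}
To each compatible $J$ is associated an almost Hermitian structure
$(\bar g_J,\bar\omega_J)$ near infinity, obtained by truncating a universal expansion in
the Tanaka-Webster curvature, the torsion and their derivatives, with these properties.
\begin{enumerate}
\item[(a)] The tensors $\bar g_J-g_\infty$ and $\bar\omega_J-\frac14d(e^r\eta)$ are in
$C^\infty_1$; the tensors $D\bar\omega_J$ and $\Ric+6\bar g_J$ are in $C^\infty_{5/2}$; and
$W^-$ is in $C^\infty_2$.
\item[(b)] If a metric on $M$ equals $\bar g_J$ near infinity, the integral over
$\{r\leq r_1\}$ of its Euler form minus its first Pontryagin form tends to
$\chi(M)-3\tau(M)+\nu(J)$ as $r_1\to\infty$.
\item[(c)] If $g$ is {\sc ache} with CR structure $J$ at infinity and $\Ric=-6g$, then
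$g-\bar g_J\in C^\infty_{3/2}$ after a diffeomorphism asymptotic to the identity.
\end{enumerate}
\end{theo}

\begin{theo}[\cite{BE1,CL1,BH}]\label{crit}
For compatible $J$ and $J'$, the difference $\nu(J)-\nu(J')$ is three times the relative
Burns-Epstein invariant. The critical points of $\nu$ among compatible CR structures are the
spherical ones. For the round sphere, $\nu=\mu=-1$.
\end{theo}

Let $J_0$ be the CR structure induced on $X$ by the complex structure of $M$. By
\cite{CY,LM}, $M$ has a complete K\"ahler-Einstein metric $(g_\KE,\omega_\KE)$ with
$\Ric=-6g_\KE$, which is {\sc ache} with CR structure $J_0$ at infinity. We choose the
coordinates on the end as in (c). Then $\omega_\KE-\bar\omega_{J_0}$ is also in
$C^\infty_{3/2}$, since up to such an error both forms are the normalized eigenform of
$W^+$ for its simple eigenvalue.

\medskip

We now introduce the gauge theory. Let $(g,I,\omega)$ be an almost Hermitian structure on
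$M$, and $T=(TM,I)$. A {\sl pair} on a Hermitian bundle $V$ of rank $2$ consists of a unitary
connection $A$ and a form $\phi\in\Omega^1(V)$. The {\sl background pair} on $T$ consists of
$\hat A=D-\frac12I(DI)$ and the identity $\theta\in\Omega^{1,0}(T)$. We write
$\phi=\alpha+\beta$, with $\alpha$ of type $(1,0)$ and $\beta$ of type $(0,1)$. The
derivative on $T^*M\otimes V$ induced by $\hat A$ and $A$ is $\nabla=\nabla'+\nabla''$, so that
$\nabla\theta=0$. In a unitary frame of $V$ we put
\[ \{\psi\wedge\xi\}=\sum_j\psi^j\wedge\bar\xi^j,\qquad
(\psi\wedge\xi^*)^j_k=\psi^j\wedge\bar\xi^k,\qquad
(\psi\xi^*)^j_k=\langle\psi^j,\xi^k\rangle . \]
Norms of forms are the Riemannian ones; thus $|\omega|^2=2$ and $\theta\theta^*=2\Id$. On
endomorphisms we use the positive operator $m(Y)=Y+(\tr Y)\Id$, whose inverse is
$Y\mapsto Y-\frac13(\tr Y)\Id$. The {\sl curvature} of a pair is $\Omega=(K,P)$, where
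\[ K=F_A+m(\phi\wedge\phi^*),\qquad P=d_A\phi . \]
Modulo scalars, it is the curvature of the $U(2,1)$-connection
$\big(\begin{smallmatrix}A&\phi\\ \phi^*&0\end{smallmatrix}\big)$ on $V\oplus\mathbb C$.

Let $\hat\Omega=(\hat K,\hat P)$ be the curvature of the background pair. Then $\hat P$ is
the torsion of $\hat A$, so it controls $\hat A-D$ and $d\omega$. The tensor $\hat\Omega$
vanishes for the complex hyperbolic plane of holomorphic sectional curvature $-4$. In general
it is controlled by $D\omega$, $D^2\omega$, $\Ric+6g$ and $W^-$. The {\sl defect}
\[ \delta=|\hat P|+|\hat K^+|+|\tr\hat K| \]
vanishes if $g$ is K\"ahler with $\Ric=-6g$.

We have $d\{P\wedge\phi\}=\tr(F_A\wedge\phi\wedge\phi^*)+\{P\wedge P\}$ and
$\tr\big(\phi\wedge\phi^*\wedge m(\phi\wedge\phi^*)\big)=0$. Hence
\begin{equation}\label{cw}
\frac3{8\pi^2}\Big(\tr(K\wedge m^{-1}K)+2\{P\wedge P\}\Big)
=(3c_2-c_1^2)(A)+\frac3{4\pi^2}\,d\{P\wedge\phi\}.
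\end{equation}
The integral of this form is the {\sl energy} of the pair. If $K$ is measured with the norm
$-\tr(Ym^{-1}Y)$ on $\mathfrak u(V)$, it is
\begin{equation}\label{energy}
\cE(A,\phi)=\frac3{8\pi^2}\int_M\big(|K^-|^2+2|P^+|^2-|K^+|^2-2|P^-|^2\big).
\end{equation}

A bundle $V$ is {\sl framed} if it is given an isometry with $T$ outside a compact set,
whose determinant extends to an isomorphism $\det V\simeq\det T$ over $M$. Framed bundles
are classified by their second Chern number $k\in\mathbb Z$ relative to $T$, and the bundle
$V_k$ is obtained by regluing $T$ over a ball. Assume that the background has bounded
geometry and that $\hat\Omega\in W^{j,2}$ for all $j$. We let $\cC_k$ be the space of pairs
on $V_k$ of local class $W^{3,2}$ whose difference with $(\hat A,\theta)$ is in $W^{3,2}$
near infinity. It is acted on by the unitary gauge transformations which differ from the
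identity by an element of $W^{4,2}$. Recall that functions in $W^{3,2}$ are continuous and
tend to zero at infinity. By \eqref{cw} and the density of compactly supported sections,
\begin{equation}\label{shift}
\cE(A,\phi)=\cE(\hat A,\theta)+3k\qquad\text{on }\cC_k .
\end{equation}

We can now build the backgrounds needed in the proof.

\begin{prop}\label{family}
Let $J$ be compatible with $H$. There is a constant $\ell$ such that, for every
$\varepsilon>0$, $M$ has a family $(g_t,\omega_t)_{t\in[0,1]}$ of complete almost Hermitian
structures, equal to $(g_\KE,\omega_\KE)$ for $t=0$, with the following properties.
\begin{enumerate}
\item[(i)] The family has bounded geometry and bounded derivatives in $t$, and the
injectivity radius tends to infinity with $r$. The map $t\mapsto\hat\Omega_t$ is smooth
with values in $W^{j,2}$, for all $j$.
\item[(ii)] The defect satisfies $\delta_t\leq\varepsilon$ everywhere.
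\item[(iii)] There is a real $1$-form $\lambda$ with $|\lambda|\leq\ell$ and
$(d\lambda)^{1,1}\geq\omega_t$ for all $t$.
\item[(iv)] The energy $\cE_t$ of the background pair satisfies
$\cE_1=\chi(M)-3\tau(M)+\nu(J)$.
\end{enumerate}
\end{prop}

\begin{proof}
Compatible structures form a contractible space, so there is a smooth path $J_s$ from
$J_0$ to $J_1=J$. Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1]$ and
to $1$ on $[2,+\infty[$. For $R$ large, set $s=t\,\zeta(r/R)$ and
\[ g_t=g_\KE+\bar g_{J_s}-\bar g_{J_0}. \]
Let $\omega_t$ be the $g_t$-self-dual part of
$\omega_\KE+\bar\omega_{J_s}-\bar\omega_{J_0}$, normalized to have length $\sqrt2$. The
metrics $g_t$ are equivalent to $g_\KE$, with constants independent of $R$, and their pointed
limits at infinity are complex hyperbolic planes.

On $\{r\leq R\}$ nothing has changed, so $\delta_t=0$. On a unit ball centered in
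$\{r\geq R\}$, the structure differs by $O(1/R)$, with all derivatives, from
$(\bar g_{J_s},\bar\omega_{J_s})$ for a constant $s$. Thus $\hat\Omega_t=O(1/R)$ there, which
gives (ii). For $r\geq2R$, the structure differs from $(\bar g_{J_t},\bar\omega_{J_t})$ by an
element of $C^\infty_{3/2}$, so $\hat\Omega_t$ is bounded in $C^\infty_{3/2}$. Its derivatives
in $t$ are bounded in $C^\infty_0$, hence in $C^\infty_{5/4}$ by interpolation. This gives (i).

For (iii), let $f<0$ be a strictly plurisubharmonic defining function of the filling. The form
$\lambda_1=-d^c\log(-f)$ is bounded, and $d\lambda_1$ is a K\"ahler form uniformly equivalent
to $\omega_\KE$ \cite{CY}. The form $\lambda_2=\frac14e^r\eta$ is bounded on the end, and
$d\lambda_2-\omega_t=O(e^{-r})$ uniformly in $t$ and $R$. For a large fixed $R_1$, put
\[ \lambda=(1-\zeta(r/R_1))\lambda_1+\zeta(r/R_1)\lambda_2 . \]
The term containing $\zeta'$ in $d\lambda$ is $O(1/R_1)$. So, for all large $R\geq2R_1$, we
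have $(d\lambda)^{1,1}\geq c\,\omega_t$ with $c>0$ independent of $t$ and $R$. It remains to
divide $\lambda$ by $c$.

For (iv), modify $(g_1,\omega_1)$ so that it equals $(\bar g_J,\bar\omega_J)$ near infinity.
The background pair changes by an element of $C^\infty_{3/2}$, so the integral of \eqref{cw}
is unchanged. Now $\hat P$ and $\hat A-D$ are $O(e^{-5r/2})$, while the level sets of $r$
have volume $O(e^{2r})$. Hence neither the exact term in \eqref{cw} nor the transgression
from $\hat A$ to $D$ contributes at infinity. Since $3c_2-c_1^2$ is the Euler form minus the
first Pontryagin form, (iv) follows from Theorem \ref{formal}(b).
\end{proof}

\section{An a priori estimate.}

In this section the background has bounded geometry, $\hat\Omega\in W^{j,2}$ for all $j$,
and $\lambda$ is as in Proposition \ref{family}(iii). The pointwise distance from $\phi$ to
the gauge orbit of $\theta$ is
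\[ \varrho=\min\big\{\,|\phi-u\theta|\ :\ u:T_x\to V_x\text{ unitary}\,\big\}. \]
Note that $|\beta|\leq\varrho$ and $|\phi|\leq2+\varrho$.

\begin{prop}\label{apriori}
There are $\varepsilon,C>0$, depending only on $\ell$, with the following property. If
$\delta\leq\varepsilon$, and if $(A,\phi)\in\cC_k$ coincides with the background pair outside a
closed set $U\subset M$, then
\[ \int_M\big(|\nabla\phi|^2+\varrho^2\big)\ \leq\
C\int_U\big(|\Omega|^2+|d_A^*\phi|^2+|\hat\Omega|^2\big). \]
\end{prop}

\begin{proof}
Denote the two integrals by $Z^2$ and $N^2$. After cutting off at infinity, we may assume that
the pair equals the background outside a compact set, which justifies all uses of Stokes'
formula. Norms are $L^2$-norms over $U$, and the constants in $\lesssim$ depend only on
$\ell$. We shall use repeatedly that $\|\delta\phi\|\lesssim N+\varepsilon Z$.

\step{First step: the form $b=d_A\beta$} Up to terms which are $O(\delta|\phi|)$, the forms
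$d_A\alpha$ and $d_A\beta$ are the skew-symmetrizations of $\nabla\alpha$ and $\nabla\beta$.
So, up to such terms,
\begin{equation}\label{types}
b^{2,0}=0,\qquad b^{0,2}=P^{0,2},\qquad \Lambda(d_A\alpha-b)=-i\,d_A^*\phi ,
\end{equation}
where $\Lambda$ is the contraction with $\omega$. Since $d_A\alpha=P-b$, we get
\begin{equation}\label{bplus}
|b^+|\lesssim|P|+|d_A^*\phi|+\delta|\phi|,\qquad
|\nabla''\alpha|+|\nabla'\beta|\lesssim|b|+|P|+\delta|\phi| .
\end{equation}
Put $S=\alpha\wedge\beta^*$, a form of type $(2,0)$. Then
\[ d\{d_A\alpha\wedge\beta\}=\tr(F_A\wedge S)+\{d_A\alpha\wedge b\}. \]
Only $F_A^{0,2}=K^{0,2}-m(\beta\wedge\alpha^*)$ contributes to the first term, and
$(\beta\wedge\alpha^*)^j_k=-\overline{S^k_j}$. Therefore
\begin{equation}\label{witten}
\int_M\{d_A\alpha\wedge b\}+\|S\|^2+\|\tr S\|^2=-\int_M\tr(K^+\wedge S).
\end{equation}
Now $\{d_A\alpha\wedge b\}=\{P\wedge b\}+(|b^-|^2-|b^+|^2)\vol$, so that
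\[ \|b^-\|^2+\|S\|^2\ \lesssim\ \|b^+\|^2+\|P\|\,\|b\|+\|K\|\,\|S\| . \]
With \eqref{bplus}, this yields
\begin{equation}\label{step1}
\|b\|+\|\nabla''\alpha\|+\|\nabla'\beta\|\ \lesssim\ N+\varepsilon Z .
\end{equation}

\step{Second step: the form $\beta$} The form $\kappa=-i\{\beta\wedge\beta\}$ is a
non-negative $(1,1)$-form, with $\omega\wedge\kappa=|\beta|^2\vol$ and
$|d\kappa|\lesssim|b|\,|\beta|$. Hence
\[ \|\beta\|^2\leq\int_Md\lambda\wedge\kappa=\int_M\lambda\wedge d\kappa
\lesssim\|b\|\,\|\beta\| , \]
and so
\begin{equation}\label{step2}
\|\beta\|\ \lesssim\ N+\varepsilon Z .
\end{equation}

\step{Third step: the form $\alpha$} For an endomorphism-valued $2$-form $Y$, define $h(Y)$ by
$h(Y)\vol=i\omega\wedge Y$, and put $Q=\alpha\alpha^*-\beta\beta^*-2\Id$. Since
$h(\phi\wedge\phi^*)=Q+2\Id$,
\[ h(F_A)=h(K)-mQ-6\Id,\qquad h(F_{\hat A})=h(\hat K)-6\Id . \]
If $\psi$ is a section of a Hermitian bundle with curvature $F$, and $\nabla\psi$ has compact
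support, then Stokes' formula for $i\omega\wedge\langle\nabla\psi,\psi\rangle$ gives
\begin{equation}\label{bk}
\|\nabla'\psi\|^2-\|\nabla''\psi\|^2=\int_M\langle h(F)\psi,\psi\rangle
+\int_Mi\,d\omega\wedge\langle\nabla\psi,\psi\rangle .
\end{equation}
We apply this to $\alpha$, a section of $T^*\otimes V$, and to $\beta$, a section of
$\bar T^*\otimes V\simeq T\otimes V$. The curvature terms are respectively
\begin{align*}
&\tr\big((h(K)-mQ)\,\alpha\alpha^*\big)-2\tr h(\hat K)+O\big(\delta(\varrho+\varrho^2)\big),\\
&\tr\big((h(K)-mQ)\,\beta\beta^*\big)-12|\beta|^2+O(\delta\varrho^2).
\end{align*}
Subtract the two identities, using $\alpha\alpha^*-\beta\beta^*=Q+2\Id$ and
$\tr(h(K)-mQ-h(\hat K))=\tr h(F_A)-\tr h(F_{\hat A})$. The result is
\begin{equation}\label{bog}\begin{split}
\|\nabla\phi\|^2+\|Q\|^2&+\|\tr Q\|^2
=2\|\nabla''\alpha\|^2+2\|\nabla'\beta\|^2+12\|\beta\|^2+\int_M\tr(h(K)Q)\\
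&+2\int_Mi\omega\wedge(\tr F_A-\tr F_{\hat A})
+O\Big(\int_U\delta\,\big(\varrho+\varrho^2+|\phi|\,|\nabla\phi|\big)\Big).
\end{split}\end{equation}
Because $V$ is framed, $\tr F_A-\tr F_{\hat A}$ is the differential of a compactly supported
form. Moreover $6i\omega=\tr F_{\hat A}-\tr\hat K$, and $\tr F_{\hat A}$ is closed. Hence
\begin{equation}\label{top}
\int_Mi\omega\wedge(\tr F_A-\tr F_{\hat A})
=-\frac16\int_U\tr\hat K\wedge(\tr F_A-\tr F_{\hat A}).
\end{equation}
The integrand on the right is $O\big(\delta(|K|+|\hat K|+\varrho+\varrho^2)\big)$. Thus the
second line of \eqref{bog} is $O(N^2+NZ+\varepsilon Z^2)$.

Finally, let $2\sigma_1^2$ and $2\sigma_2^2$ be the eigenvalues of $\alpha\alpha^*$, with
$\sigma_j\geq0$. Then
\[ \varrho^2=|\beta|^2+2\sum_j(\sigma_j-1)^2,\qquad |\sigma_j^2-1|\leq|Q|+|\beta|^2 . \]
We bound $(\sigma_j-1)^2$ by $(\sigma_j^2-1)^2$ where $|\beta|\leq1$, and by $|\sigma_j^2-1|$
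elsewhere. This gives $\varrho^2\lesssim|Q|^2+|\beta|^2$. Together with \eqref{step1},
\eqref{step2} and \eqref{bog}, it implies $Z^2\lesssim N^2+NZ+\varepsilon Z^2$, and the
proposition follows for $\varepsilon$ small.
\end{proof}

The equations that we shall study are perturbations of $\cF(A,\phi)=0$, where
\[ \cF(A,\phi)=(K^+,\,P^-,\,d_A^*\phi). \]
The first two components are the negative terms in \eqref{energy}, and the third makes the
system elliptic modulo gauge transformations. For the K\"ahler-Einstein background, the
identities above determine all the solutions.

\begin{prop}\label{unique}
Let the background be $(g_\KE,\omega_\KE)$. If $(A,\phi)\in\cC_k$ and $\cF(A,\phi)=0$, then
$k=0$ and $(A,\phi)$ is gauge equivalent to $(\hat A,\theta)$.
\end{prop}

\begin{proof}
Here $\delta=0$, so \eqref{types} is exact, and \eqref{witten}, \eqref{bog} and \eqref{top}
extend to $\cC_k$ by density. The equations $P^-=0$ and $d_A^*\phi=0$ together mean that
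$(d_A\alpha)^{1,1}=*\,b^{1,1}$. Hence $\{d_A\alpha\wedge b\}=|b^{1,1}|^2\vol$, and
\eqref{witten} gives $S=0$, $\nabla'\beta=0$ and $\nabla''\alpha=0$. In particular
$F_A^{0,2}=0$, and $\bar\beta$ is a holomorphic section of a holomorphic bundle. Near infinity
$\alpha$ is invertible, so $S=0$ forces $\beta=0$ there, and therefore everywhere. Now
\eqref{bog} and \eqref{top} give $\nabla\phi=0$ and $Q=0$. Thus $\phi=u\theta$, where
$u:T\to V_k$ is a parallel isometry asymptotic to the framing.
\end{proof}

\section{Proof of Theorem \ref{theo1}.}

We fix the family of Proposition \ref{family}, with $\varepsilon$ so small that Proposition
\ref{apriori} and the Appendix apply. The bundles attached to different values of $t$ are
identified by isometries which are bounded with all their derivatives.

Where $\varrho<1/5$, the map $\alpha$ is invertible, and we denote by $u_\phi:T\to V$ the
unitary factor in its polar decomposition. Identifying $V$ with $T$ by $u_\phi$ will be
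called the {\sl polar gauge}. Let $p$ be a section of the target bundle of $\cF$ for $V=T$.
We define $\Theta(\phi)p$ by transporting $p$ to $V$ with $u_\phi$, and multiplying by a
cut-off function of $\varrho$ which equals $1$ for $\varrho\leq1/10$ and is supported in
$\{\varrho<1/5\}$. The function $\Theta$ is smooth, gauge equivariant, and bounded with all its
derivatives. For a path $p=(p_t)$, we consider the equation
\begin{equation}\label{eq}
\cF_t(A,\phi)=\Theta(\phi)\,p_t ,\qquad t\in[0,1],\quad(A,\phi)\in\cC_k .
\end{equation}
Let $\cM_k$ be the set of its solutions $(t,A,\phi)$ modulo gauge transformations. Solutions
are smooth in local Coulomb gauges.

The path $p$ ranges over a Banach space $\cP$ chosen in the usual way. Take a countable dense
family of smooth sections with compact support in $]0,1]\times M$. Then $\cP$ consists of
their $\ell^1$-combinations, with weights so large that $\cP$ embeds continuously in
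$C^j([0,1],W^{j,2})$ for each $j$. In particular $p_0=0$.

We shall show that, for generic $p$, the space $\cM_0$ is a compact $1$-manifold with exactly
one boundary point over $t=0$. This relies on four facts.

\fact{1} {\sl Modulo gauge transformations, and for fixed $t$, the linearization of
\eqref{eq} is Fredholm of index $4k$. It is invertible at the solution for $t=0$.}

Let $L$ be the linearization of $\cF_t$, completed by the gauge-fixing operator
\begin{equation}\label{slice}
(a,u)\longmapsto d_A^*a-m(u\phi^*-\phi u^*).
\end{equation}
On the infinitesimal gauge transformation $(-d_A\xi,\xi\phi)$, the latter takes the value
$-d_A^*d_A\xi-m(\xi\phi\phi^*+\phi\phi^*\xi)$. This operator in $\xi$ is self-adjoint and
non-positive for the norm of \eqref{energy}, coercive at infinity, and injective. So it is
invertible, and \eqref{slice} defines slices for the action of the gauge group. The action is
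free, and the quotient of $\cC_k$ is a Hilbert manifold.

We show in the Appendix that $L:W^{3,2}\to W^{2,2}$ is invertible at each background pair.
Changing the pair in $\cC_0$, or adding the derivative of $\Theta(\phi)p_t$, changes $L$ by a
compact operator. Thus the index is zero for $k=0$.

For general $k$, take a pair equal to the background outside a compact set. The operator is
then Fredholm, and the relative index theorem \cite{GL} reduces the computation of its index
to a closed manifold. The principal part of $L$ is the sum of $d^*\oplus d^+$ on
$\Omega^1(\mathfrak u(V))$ and of $d^*\oplus d^-$ on $\Omega^1(V)$. Increasing $c_2(V)$ by one,
with $\det V$ fixed, changes the index of the first by $8$ \cite{DK}. It changes the complex
index of the second by twice the change in $\operatorname{ch}_2(V)$, that is by $-2$. The real
index of $L$ is therefore $8k-4k=4k$.

\fact{2} {\sl For a dense set of $p\in\cP$, the spaces $\cM_k$ with $k<0$ are empty, and
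$\cM_0$ is a $1$-manifold whose boundary lies over $\{0,1\}$, with exactly one point over
$t=0$.}

Over $t=0$, this follows from Proposition \ref{unique}, Fact 1 and the implicit function
theorem. Consider a solution with $t>0$. Let $\Psi\in L^2$ be orthogonal to the image of the
linearization of \eqref{eq} in the variables $(A,\phi,p)$. Near infinity, $\Theta(\phi)$ is an
isometry, so varying $p$ shows that $\Psi$ vanishes there. Moreover $(\Psi,0)$ is in the
kernel of the adjoint of the completed linearization, which is an operator of Dirac type. As
$M$ is connected, unique continuation \cite{Ar} gives $\Psi=0$. Hence the linearization is
onto. By the Sard-Smale theorem, for a residual set of $p$, the part of $\cM_k$ over $]0,1]$
is a manifold of dimension $4k+1$, with boundary over $t=1$. This dimension is negative when
$k<0$.

\smallskip

We now fix such a $p$. Constants may depend on it and on the family of backgrounds.

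\fact{3} {\sl On $\cM_0$, the quantities $\int_M(|\Omega|^2+|\nabla\phi|^2+\varrho^2)$ and
$\sup|\phi|$ are bounded.}

Indeed $|\cF_t(A,\phi)|\leq|p_t|$, so \eqref{energy} and \eqref{shift} bound $\Omega$ in
$L^2$. Proposition \ref{apriori} with $U=M$ then bounds $\nabla\phi$ and $\varrho$ in $L^2$.
For the last assertion, let $D_A$ be the Levi-Civita connection coupled to $A$. The
Weitzenb\"ock formula reads
\[ \langle2d_A^*P^-+d_Ad_A^*\phi,\phi\rangle=\langle D_A^*D_A\phi,\phi\rangle+\Ric(\phi,\phi)
+2*\tr(F_A^+\wedge\phi\wedge\phi^*). \]
Here $F_A^+=K^+-m\Phi$, where $\Phi=(\phi\wedge\phi^*)^+$ is skew-Hermitian. So the last term
is $2|\Phi|^2+2|\tr\Phi|^2+O(|\phi|^2)$. By \eqref{eq}, the left-hand side is
$O\big((1+|\phi|+|D_A\phi|)\,|\phi|\big)$. It follows that
$d^*d\,(1+|\phi|^2)\leq C(1+|\phi|^2)$. Since $|\phi|\leq2+\varrho$, the mean value inequality
bounds $\phi$ uniformly.

\fact{4} {\sl Let $B$ be a ball of a fixed radius smaller than the injectivity radius. There
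is $\varepsilon_1>0$ with the following property. If a solution on $B$, with $\phi$ bounded as
in Fact 3, satisfies
\[ \int_B\big(|\Omega|^2+|\nabla\phi|^2+\varrho^2\big)\leq\varepsilon_1, \]
then $\varrho<1/10$ on $\frac12B$, and in the polar gauge}
\begin{equation}\label{local}
\|(A,\phi)-(\hat A,\theta)\|^2_{W^{3,2}(\frac12B)}\leq
C\int_B\big(|\nabla\phi|^2+\varrho^2\big)+C\|(\hat\Omega_t,p_t)\|^2_{W^{3,2}(B)} .
\end{equation}

As $\phi$ is bounded, so are $F_A-K$ and $F_A^+$. On a small ball where $\Omega$ is small in
$L^2$, Uhlenbeck's theorem \cite{U1} provides a Coulomb gauge in which $A$ is small in
$W^{1,2}$. The bound on $F_A^+$ then gives interior $W^{1,q}$-bounds on $A$ for all
$q<\infty$, and \eqref{eq} bootstraps them to interior bounds on all derivatives of $A$ and
$\phi$. By interpolation, $\varrho$ and the derivatives $\nabla^j\phi$ are then uniformly small
on $\frac34B$, for $j$ in any fixed range.

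In the polar gauge, write $\alpha=(1+y)\theta$ with $y$ Hermitian, and $A=\hat A+a$. Then
$\nabla\alpha=(d_{\hat A}y+a(1+y))\theta$. The skew-Hermitian part of this identity determines
$a$, and gives $|a|\leq C|\nabla\phi|$. So $\psi=(a,\phi-\theta)$ is small in $C^2$, and its
$L^2$-norm is controlled by the integral in \eqref{local}.

By the implicit function theorem, a small gauge transformation $e^\xi$, with $\xi=0$ on the
boundary of $\frac34B$, achieves $d_{\hat A}^*a=0$. Pairing this equation with $\xi$ shows that
the $W^{1,2}$-norm of $\xi$ is controlled by the $L^2$-norm of the original $a$. In the new
gauge, \eqref{eq} is a first order elliptic system for $\psi$. Its lower order coefficients
are bounded with their derivatives, and its right-hand side is linear in $\hat\Omega_t$ and
$p_t$. Interior estimates bound $\psi$ in $W^{4,2}(\frac12B)$ as required. The return to the
polar gauge is given by a smooth function of $\phi-\theta$, and costs one derivative. This
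proves \eqref{local}.

\begin{prop}\label{compact}
The space $\cM_0$ is compact.
\end{prop}

\begin{proof}
Let $(t_i,A_i,\phi_i)$ be a sequence in $\cM_0$, with $t_i\to t$. We pass to subsequences
without further mention.

\step{The limit} By Fact 3, the measures $|\Omega_i|^2\vol$ have bounded mass. The first
paragraph of the proof of Fact 4 and the usual patching of gauges \cite[section 4.4]{DK} give
a finite set $\Sigma$ of points where these measures concentrate, outside of which the sequence
converges modulo gauge in $C^\infty_{\rm loc}$. The limit $(A,\phi)$ solves \eqref{eq}; the form
$\phi$ is bounded, and $\Omega$, $\nabla\phi$ and $\varrho$ are in $L^2$. In particular $F_A$ is
in $L^2$ near $\Sigma$. By \cite{U2}, the bundle extends over $\Sigma$ in such a way that $A$ is
of class $W^{1,2}$. The equations hold weakly across $\Sigma$, and the same bootstrap shows that
$(A,\phi)$ is a smooth solution on a bundle $V$ over $M$.

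Fact 4 applies to the limit on all balls outside a compact set. So there is $r_1$ such that
$\Sigma\subset\{r<r_1-1\}$ and $\varrho<1/10$ on $\{r\geq r_1-1\}$. Summing \eqref{local} over a
cover shows that, in the polar gauge, $(A,\phi)-(\hat A,\theta)$ is in $W^{3,2}$ on the end.

\step{The limit bundle is framed} By Facts 3 and 4, the zero set of $\det\alpha_i$ is covered
by a bounded number of unit balls. The part of it lying in $\{r\geq r_1-1\}$ leaves every
compact set as $i\to\infty$. As the injectivity radius tends to infinity, this part is a finite
disjoint union of compact sets, each contained in an embedded $4$-ball in $\{r>r_1\}$. It
therefore defines the zero class in $H^2_c(\{r>r_1\};\mathbb Z)$. The whole zero set defines the
zero class in $H^2_c(M;\mathbb Z)$, because $V_0$ is framed. Hence the remaining part defines the
zero class in $H^2_c(\{r<r_1\};\mathbb Z)$.

In other words, $\det u_{\phi_i}$ extends from $\{r=r_1\}$ to both sides, and the extension to
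the outer side can be taken equal to $\det u_{\phi_i}$ near infinity. Over $\{r\leq r_1\}$, the
bundles $V$ and $V_0$ are isomorphic away from small balls around $\Sigma$, and such balls do not
affect $H^2$. So $u_\phi$ is a framing of $V$, and $(t,A,\phi)\in\cM_k$ for some $k$.

\step{No energy is lost} The negative terms in \eqref{energy} are bounded pointwise by a
multiple of $|p_{t_i}|^2$, so their integrals converge to those of the limit. Fatou's lemma for
the positive terms and \eqref{shift} give
\[ \cE_t+3k=\cE(A,\phi)\leq\lim\cE(A_i,\phi_i)=\cE_t . \]
Thus $k\leq0$, and $k=0$ by Fact 2. Equality holds, so $|\Omega_i|^2$ converges to $|\Omega|^2$
in $L^1(M)$. Consequently $\Sigma$ is empty, and the integrals of $|\Omega_i|^2$ over
$\{r\geq r_1-1\}$ tend to zero as $r_1\to\infty$, uniformly in $i$.

\step{Convergence on the end} Let $\varepsilon_2>0$. Choose $r_1$ so large that the following
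are at most $\varepsilon_2$ on $U=\{r\geq r_1-1\}$: the $L^2$-norms of the $\Omega_i$, the
$W^{3,2}$-norms of $\hat\Omega_{t_i}$ and $p_{t_i}$, and the $W^{3,2}$-norm of
$(A,\phi)-(\hat A,\theta)$ in the polar gauge. On the shell $\{r_1-1\leq r\leq r_1\}$, put
$(A_i,\phi_i)$ in the polar gauge and join it to the background pair with a cut-off function.
This produces a pair equal to the background outside $U$, and to $(A_i,\phi_i)$ on
$\{r\geq r_1\}$. Its bundle is framed, by the second step. Proposition \ref{apriori} gives, for
large $i$,
\[ \int_{\{r\geq r_1\}}\big(|\nabla\phi_i|^2+\varrho_i^2\big)\leq C\varepsilon_2^2 , \]
with $C$ independent of $r_1$. By Fact 4, if $\varepsilon_2$ is small, the polar gauge of
$(A_i,\phi_i)$ is defined on $\{r\geq r_1+1\}$, and the pair is there within $C\varepsilon_2$
of the background in $W^{3,2}$.

We may arrange that the gauges giving convergence on compact sets are the polar gauges on the
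end, since the transition maps converge. The sequence then converges in $\cC_0$ modulo gauge
transformations.
\end{proof}

We can now conclude. A compact $1$-manifold has an even number of boundary points, so Fact 2
and Proposition \ref{compact} provide a solution $(A,\phi)\in\cC_0$ of \eqref{eq} at $t=1$.
By Proposition \ref{family}(iv), \eqref{shift} and \eqref{energy},
\[ \chi(M)-3\tau(M)+\nu(J)=\cE(A,\phi)\geq-C_0\int_M|p_1|^2 , \]
where $C_0$ is a universal constant. Since $p$ can be taken arbitrarily small, the inequality
is proved. If equality holds, then $J$ minimizes $\nu$ among compatible CR structures, so it is
spherical by Theorem \ref{crit}.\qed

\begin{proof}[Proof of Theorem \ref{theo2}]
Take for $M$ the ball in $\mathbb C^2$. Then $\nu(J)\geq-1$, and $\nu=3\mu+2$ by Theorem
\ref{crit}. In case of equality, $J$ is spherical. Its developing map is a local CR
diffeomorphism from $S^3$ to the round sphere, hence a covering, hence a diffeomorphism.
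\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Bogomolov and de Oliveira \cite{BO}, the minimal model of a compact strictly pseudoconvex
surface has a small deformation which is Stein. By Gray's theorem, the contact structure on the
boundary is unchanged. Each blow-up increases $\chi-3\tau$ by $4$, so the first assertion
follows. A convex cocompact complex hyperbolic surface is the interior of such a surface, and
the right-hand side of \eqref{bh} vanishes for it. Its CR structure at infinity therefore
realizes equality in \eqref{my}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix one compatible $J$. Then $3\tau-\chi\leq\nu(J)$ for all Stein fillings. On the circle
bundle, take the invariant CR structure of constant curvature, for which
$\nu=n+(q-1)^2/n-3$ by \cite[Corollary 1.3]{BHR}. When $n=q-1$, the disk bundle is a minimal
strictly pseudoconvex surface, so it can be deformed to a Stein filling. It has
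$3\tau-\chi=2q-5=\nu$.
\end{proof}

\begin{rem}
The Stein condition is used twice, both times in section 2: it provides the K\"ahler-Einstein
metric from which the deformation starts, and the bounded form $\lambda$. In the case of
equality, we do not claim that $M$ itself carries a complex hyperbolic metric.
\end{rem}

\section*{Appendix: the linearized operator.}

We prove that the operator $L$ of Fact 1 is invertible at a background pair whose defect is
smaller than a universal constant. Write a variation of $(\hat A,\theta)$ as $(a,u)$, with
\[ a=x-x^*,\qquad u=y\theta+v,\qquad z=-\tfrac12\,v\wedge\theta^* . \]
Here $x\in\Omega^{0,1}(\End T)$, $y\in\Omega^0(\End T)$ and $v\in\Omega^{0,1}(T)$. The map
$v\mapsto z$ is an isomorphism onto $\Omega^{0,2}(\End T)$.

Suppose first that the background is K\"ahler. The variation of $K^{0,2}$ is $\db x-2mz$. The
variation of $Q$ is $2(y+y^*)$, and $i\Lambda\partial x=-\db^*x$. Hence the variation of $h(K)$
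and the operator \eqref{slice} are, up to non-zero constants, the Hermitian and skew-Hermitian
parts of $\db^*x-2my$.

By \eqref{types}, the pair $(P^-,d_A^*\phi)$ is equivalent to the $(1,1)$-form
$(d_A\alpha)^{1,1}-*(d_A\beta)^{1,1}$, whose variation is $(\db y+x)\wedge\theta-*\partial v$.
For every compactly supported $x'\in\Omega^{0,1}(\End T)$, Stokes' formula gives
\[ \int_M\langle x'\wedge\theta,*\partial v\rangle=\int_M\{x'\wedge\theta\wedge\partial v\}
=-\int_M\tr(\db x'\wedge\theta\wedge v^*)=-2\int_M\langle x',\db^*z\rangle . \]
Since $|x'\wedge\theta|^2=2|x'|^2$, this means that $*\partial v=-(\db^*z)\wedge\theta$.

Put $w=y+z$ and $\cD=\db+\db^*$. Up to parallel isomorphisms, we have found
\[ L(x,w)=(\cD x-2mw,\ \cD w+x). \]
The operator $\cD$ is formally self-adjoint and commutes with $m$. If the first component is
measured with the weight $(2m)^{-1}$, the cross terms cancel:
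\[ \|L(x,w)\|^2=\|(2m)^{-1/2}\cD x\|^2+\|\cD w\|^2+\|x\|^2+\|(2m)^{1/2}w\|^2 . \]
The formal adjoint of $L$ has the same form, and satisfies the same identity.

For an almost Hermitian background, let $\cD$ be the operator with the same symbol built from
$\nabla$. The formula for $L$ and the self-adjointness of $\cD$ then hold up to terms of order
zero which are linear in the torsion, hence $O(\delta)$. For small $\delta$ we still get
$\|\psi\|\leq C\|L\psi\|$ and $\|\psi\|\leq C\|L^*\psi\|$ in $L^2$. Since the geometry is
bounded, elliptic estimates show that $L:W^{j+1,2}\to W^{j,2}$ is an isomorphism for every $j$.

\end{document}
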